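\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem*{lemma*}{Lemma}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Oh}{\mathcal{O}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\Def}{\operatorname{Def}}
\newcommand{\Tot}{\operatorname{Tot}}

\begin{document}

\title[Obstructed terminal Calabi-Yau varieties]{Semicosimplicial DGLAs and obstructed terminal Calabi-Yau varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the Bogomolov-Tian-Todorov theorem fails for Calabi-Yau varieties with factorial terminal singularities, in every dimension $n\geq 4$, by solving the Maurer-Cartan equation of a semicosimplicial DGLA. Obstructed terminal Fano varieties and obstructed isolated Gorenstein terminal singularities are obtained as applications.
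\end{abstract}

\maketitle

\section*{Introduction}

Let $X$ be a normal complex projective variety with trivial dualizing sheaf. When $X$ is smooth, its deformations are unobstructed by the Bogomolov-Tian-Todorov theorem \cite{bogomolov,tian,todorov}. The minimal model program, however, produces varieties with $\mathbb{Q}$-factorial terminal singularities, and so one asks whether the theorem holds for these. Namikawa \cite{namikawa94} proved that it does for Calabi-Yau threefolds. In higher dimension, unobstructedness is known for ordinary double points and terminal quotient singularities \cite{kawamata,ran}, for terminal symplectic varieties \cite{namikawa01} and, by a recent theorem of Friedman \cite{friedman}, for isolated Du Bois local complete intersection singularities when $H^1(\Oh_X)=0$; see also \cite{friedman-laza,imagi}. In the opposite direction, Gross \cite{gross} found in 1994 obstructed Calabi-Yau varieties with canonical singularities. His examples are not terminal.

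The same question arises for Fano varieties and for germs. Terminal Fano threefolds are unobstructed \cite{namikawa97,sano16}, and so are weak Fano manifolds \cite{sano14}, while klt Fano varieties need not be (see \cite{petracci-villa} and the references there). Gorenstein terminal singularities are unobstructed in dimension three, where they are hypersurfaces, and Filip and Zalar \cite{filip-zalar} have shown that the toric ones are unobstructed in dimension four. As far as we know, no obstructed terminal example was known in any of the three settings.

We show that the answer is negative in all three, and in every dimension $n\geq 4$. For instance, there is a Calabi-Yau fourfold with factorial terminal hypersurface singularities whose Kuranishi space is, up to smooth factors, the formal spectrum of
\begin{equation}\label{equ.fourfold}
\C[[u,v_1,v_2,v_3]]/(u^2,uv_1,uv_2,uv_3).
\end{equation}
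The same ring occurs for a Calabi-Yau fourfold and for a Fano fourfold having a single Gorenstein terminal singular point. Thus neither ``isolated'' nor ``complete intersection'' can be removed from Friedman's theorem, even for terminal singularities, and ``toric'' cannot be removed from the theorem of Filip and Zalar. We also find that a flop of minimal fourfolds can destroy unobstructedness, that obstructions of arbitrarily high order occur, and that the Kuranishi space of a terminal variety with trivial canonical class can be generically nonreduced.

Our varieties are divisors $X=\{F=0\}$ in a $\PP^n$-bundle $Y$ over $\PP^1$. This bundle, and the observation that some of its anticanonical divisors do not follow its one-parameter deformation, are taken from \cite{gross}. Gross considers the divisors which do follow the deformation; these are never terminal (Remark \ref{rem.gross}). The new point is that, for $n\geq 4$, a divisor can follow it \emph{to a positive finite order only}, and that such a divisor can be terminal. To see this one needs the scheme structure of the Kuranishi space. We obtain it from a nonabelian gluing condition, which we express in the language of descent data used by Fiorenza, Manetti and Martinengo \cite{FMM}, passing as they do to a semicosimplicial subalgebra with discrete descent groupoid. The whole deformation theory of $X$ is reduced in this way to a single equation
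\begin{equation}\label{equ.MC}
e^{u\xi}F_0=F_1,
\end{equation}
where $u$ is a scalar, $\xi$ is a fixed vector field on the intersection of two charts, and $F_0,F_1$ are deformations of $F$ on these charts. In turn, (\ref{equ.MC}) splits into interpolation problems for polynomials in one variable.
\bigskip

Sections 1 and 2 set up the descent data and collect the known results which reduce the problem to (\ref{equ.MC}). The equation is solved in Section 3, up to a determinant computed in the Appendix. Section 4 contains the main theorem and Section 5 its geometric consequences.
\bigskip

We work over $\C$. Two complete local rings are said to agree \emph{up to smooth factors} if they become isomorphic after adjoining finitely many power series variables to each. The Kuranishi space of $X$ is the formal spectrum of the hull of the functor $\Def_X$ of flat deformations, and $X$ is \emph{obstructed} if $\Def_X$ is not smooth.

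\section{Divisors and descent data}\label{sec.descent}

Let $Y$ be a smooth variety, $L$ a line bundle on $Y$, and $F$ a nonzero section of $L$ with zero scheme $X$. Denote by $\D$ the sheaf of differential operators of order at most one on $L$, so that there is an exact sequence
\[
0\to\Oh_Y\to\D\to\T_Y\to 0.
\]
We put $\D$ in degree $0$ and $L$ in degree $1$, and define a sheaf $\g$ of differential graded Lie algebras by the commutator on $\D$ and the rules
\[
[\theta,G]=\theta(G),\qquad d\theta=-\theta(F),\qquad \theta\in\D,\quad G\in L;
\]
compare \cite{iacono-manetti}. For a local Artin algebra $(A,\m_A)$, every section $G$ of $L\otimes\m_A$ satisfies the Maurer-Cartan equation, and the gauge action is $e^\theta*G=e^\theta(F+G)-F$.

Assume that $Y=U_0\cup U_1$, with $U_i$ open and $H^1(U_i,\D)=0$, and write $U_{01}=U_0\cap U_1$. The \v{C}ech semicosimplicial DGLA of $\g$ has only two nonzero terms:
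\[
\g^\Delta:\qquad \g(U_0)\times\g(U_1)\rightrightarrows\g(U_{01}).
\]
Its groupoid of descent data over $A$, in the sense of \cite[Section 1]{FMM}, has for objects the triples
\[
(\theta,F_0,F_1),\qquad \theta\in\D(U_{01})\otimes\m_A,\quad F_i\in F+L(U_i)\otimes\m_A,\quad e^\theta F_0=F_1,
\]
and its morphisms are given by the action of $\prod_i\exp(\D(U_i)\otimes\m_A)$. Since $H^1(U_i,\D)=0$, every deformation of the pair $(U_i,L|_{U_i})$ is trivial; moreover the infinitesimal automorphisms of the trivial deformation form the sheaf $\exp(\D\otimes\m_A)$. Hence this groupoid is equivalent to the groupoid of deformations of the triple $(Y,L,F)$. A flat deformation of a Cartier divisor is a relative Cartier divisor, so these are the same as the deformations of the embedding $X\subset Y$ in which both schemes are allowed to vary. We write $\Def_{X\subset Y}$ for the functor of their isomorphism classes.

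Given $\xi\in\D(U_{01})$, we consider the semicosimplicial subalgebra
\[
\h^\Delta:\qquad \big(L(U_0)\times L(U_1)\big)[-1]\rightrightarrows\C\xi\oplus L(U_{01})[-1]
\]
of $\g^\Delta$. Its first term vanishes in degree zero. Its descent groupoid is therefore discrete, and reduces to the set
\[
M_F(A)=\left\{(u,F_0,F_1)\ \middle|\ u\in\m_A,\ F_i\in F+L(U_i)\otimes\m_A,\ e^{u\xi}F_0=F_1\right\}
\]
of solutions of (\ref{equ.MC}); here and below $\xi\neq 0$. The total complex of $\h^\Delta$ lives in degrees $1$ and $2$, and
\begin{equation}\label{equ.H2}
H^2(\Tot\h^\Delta)=\frac{L(U_{01})}{L(U_0)+L(U_1)+\C\,\xi(F)}.
\end{equation}

\section{Overview of comparison results}\label{sec.overview}

To a semicosimplicial DGLA $\mathfrak{l}^\Delta$ is attached the Thom-Whitney DGLA $\Tot_{TW}(\mathfrak{l}^\Delta)$, which is naturally quasi-isomorphic, as a complex, to $\Tot\mathfrak{l}^\Delta$. Its relation to descent data is due to Hinich.

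\begin{proposition}[\cite{hinich}; \cite{FMM}, Sections 2 and 3]\label{prop.hinich}
If all terms of $\mathfrak{l}^\Delta$ are concentrated in nonnegative degrees, the groupoid of descent data of $\mathfrak{l}^\Delta$ is naturally equivalent to the Deligne groupoid of $\Tot_{TW}(\mathfrak{l}^\Delta)$.
\end{proposition}

Consequently the functor of isomorphism classes of descent data has tangent space $H^1(\Tot\mathfrak{l}^\Delta)$ and a complete obstruction theory with values in $H^2(\Tot\mathfrak{l}^\Delta)$, both natural in $\mathfrak{l}^\Delta$. By the standard smoothness criterion \cite[Theorem 3.6.5]{manetti}, a morphism which is surjective on $H^1$ and injective on $H^2$ induces a smooth morphism of these functors. We combine this with the argument of Horikawa's costability theorem \cite{horikawa}, which we repeat because $X$ is singular.

\begin{proposition}\label{prop.smooth}
In the situation of Section \ref{sec.descent}, suppose that the class of $\xi$ spans $H^1(Y,\D)$ and that $H^2(Y,\T_Y\otimes L^{-1})=0$. Then the natural morphism $M_F\to\Def_X$ is smooth.
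\end{proposition}

\begin{proof}
The quotient $\Tot\g^\Delta/\Tot\h^\Delta$ is the complex
\[
\D(U_0)\oplus\D(U_1)\to\D(U_{01})/\C\xi
\]
in degrees $0$ and $1$, and its differential is surjective by the first assumption. So $\h^\Delta\to\g^\Delta$ is surjective on $H^1$ and bijective on $H^2$, and $M_F\to\Def_{X\subset Y}$ is smooth.

Next let $A'\to A$ be a small extension with kernel $J$, let $X_A\subset Y_A$ be a deformation of the embedding, and let $X_{A'}$ be a lifting of $X_A$. Over an affine open subset of $Y$, the scheme $Y_A$ has a smooth lifting to $A'$, unique up to isomorphism, and by smoothness the embedding extends to $X_{A'}$. Two extensions differ by a section of $\T_Y|_X\otimes J$, which lifts to $\T_Y\otimes J$. Thus liftings of $Y_A$ equipped with an embedding of $X_{A'}$ exist locally and are locally isomorphic, and their sheaf of automorphisms is $\T_Y(-X)\otimes J$. The obstruction to gluing them lies in $H^2(Y,\T_Y(-X))\otimes J=0$. Hence $\Def_{X\subset Y}\to\Def_X$ is smooth.
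\end{proof}

In the applications we shall also use the following result, which goes back to Schlessinger \cite{schlessinger}.

\begin{proposition}[\cite{artin}, Part I, Section 9; \cite{ilten-robins}, Appendix]\label{prop.depth}
Let $Z$ be a Cohen-Macaulay variety whose singular locus has codimension at least three. Then restriction to the smooth locus is an isomorphism $\Def_Z\to\Def_{Z_{\mathrm{reg}}}$.
\end{proposition}

\section{The scroll and its Maurer-Cartan equation}\label{sec.scroll}

Fix $n\geq 4$, put $m=n-1$, and fix $d\in\{n-1,n,n+1\}$. Consider variables with bidegrees
\[
\begin{array}{c|cccc}
 & s_0,s_1 & z & y_1,\dots,y_m & x\\ \hline
\deg & (0,1) & (1,0) & (1,-1) & (1,-2)
\end{array}
\]
and let $Y$ be the quotient of $(\A^2\setminus 0)\times(\A^{n+1}\setminus 0)$ by the corresponding action of $(\C^*)^2$. The map $p=[s_0:s_1]\colon Y\to\PP^1$ is the $\PP^n$-bundle associated with $\mathcal{E}=\Oh\oplus\Oh(1)^{m}\oplus\Oh(2)$. Adding up the degrees gives $\omega_Y^{-1}=\Oh_Y(n+1,-m)$. We set
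\[
H=\Oh_Y(1,0),\qquad L=\Oh_Y(d,-m),\qquad \Gamma=\{x=y_1=\dots=y_m=0\}.
\]
The curve $\Gamma$ is a section of $p$, of codimension $m+1$ in $Y$. Finally, let
\[
U_i=\{s_i\neq0\}\cong\A^1\times\PP^n,\qquad \xi=\frac{z}{s_0s_1}\,\frac{\partial}{\partial x}.
\]
The operator $\xi$ preserves bidegrees, so it is a section of $\D$ over $U_{01}$.

\begin{lemma}\label{lem.cohomology}
For every nonzero $F\in H^0(Y,L)$, the morphism $M_F\to\Def_X$ is smooth.
\end{lemma}

\begin{proof}
We check the hypotheses of Proposition \ref{prop.smooth}. The sheaves $\Oh$ and $\T$ have no higher cohomology on $\A^1\times\PP^n$, so $H^1(U_i,\D)=0$. Since $H^1(Y,\Oh_Y)=0$, the space $H^1(Y,\D)$ injects into $H^1(Y,\T_Y)$. Since $H^1(Y,p^*\T_{\PP^1})=0$, the latter is a quotient of
\[
H^1(Y,\T_{Y/\PP^1})=H^1(\PP^1,\mathcal{E}nd(\mathcal{E})/\Oh)=H^1(\PP^1,\Oh(-2)).
\]
The summand $\Oh(-2)$ consists of the multiples of $z\,\partial/\partial x$, so this space is spanned by $\xi$.

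On a fibre of $p$, the sheaf $\T_Y\otimes L^{-1}$ is an extension of $\Oh(-d)$ by $\T_{\PP^n}(-d)$. As $d\geq 2$ and $n\geq 4$, both have vanishing cohomology in degrees $\leq 2$. Hence $H^2(Y,\T_Y\otimes L^{-1})=0$.
\end{proof}

Let $V_0\subset H^0(Y,L)$ be the space of sections of multiplicity at least $m$ along $\Gamma$. For $2\leq k\leq m-1$, the monomial
\[
G_k=s_0^{k-1}x^ky_1^{m-1-k}z^{d-m+1}
\]
is a section of $L$ of multiplicity $m-1$ along $\Gamma$. For $1\leq e\leq m-1$ define the positive integer
\[
N_e=e\sum_{\substack{e<c\leq m\\ c-e\text{ odd}}}\binom{2m-c-1}{m-1},
\]
put $N=\sum_e N_e$, and let $K\subset\A^1\times\A^N$ be the scheme with equations
\[
u^ev_{e,i}=0,\qquad 1\leq e\leq m-1,\quad 1\leq i\leq N_e.
\]

\begin{proposition}\label{prop.equation}
There is a linear map $v\colon H^0(Y,L)\to\A^N$ with the following properties:
\begin{enumerate}
\item for every $F\neq0$, the functor $M_F$ is pro-represented by a power series ring over the completed local ring of $K$ at $(0,v(F))$;
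\item the kernel of $v$ is $V_0$;
\item the vector $v(G_k)$ has exactly one nonzero coordinate, which is one of the $v_{k,i}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put $w=s_0s_1x/z$, so that $\xi(w)=1$. A section of $L$ over $U_{01}$ can be written in a unique way as a finite sum
\begin{equation}\label{equ.expansion}
\sum_{a+b+|\gamma|=m}\frac{y^\gamma z^{d-|\gamma|}}{s_0^a\,s_1^b}\,P_{a,b,\gamma}(w),\qquad a,b\in\mathbb{Z},\quad\gamma\in\mathbb{N}^m,
\end{equation}
where $P_{a,b,\gamma}$ is a polynomial of degree at most $d-|\gamma|$. Indeed the term $w^j$ corresponds to the monomial
\[
s_0^{j-a}s_1^{j-b}x^jy^\gamma z^{d-|\gamma|-j}.
\]
This monomial is regular on $U_0$ if and only if $j\geq b$, and on $U_1$ if and only if $j\geq a$. Its multiplicity $j+|\gamma|$ along $\Gamma$ is at least $m$ if and only if $j\geq a+b$.

The operator $e^{u\xi}$ replaces each $P(w)$ by $P(w+u)$. Expanding $F_0$ as in (\ref{equ.expansion}), we see that an element of $M_F(A)$ consists of $u\in\m_A$ and of polynomials $P=P_{a,b,\gamma}\in A[w]$ of degree at most $d-|\gamma|$, reducing to those of $F$, such that
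\begin{equation}\label{equ.divisibility}
w^b\mid P\qquad\text{and}\qquad (w-u)^a\mid P.
\end{equation}
A condition with nonpositive exponent is empty. If $\max(a,b)>d-|\gamma|$ then $P=0$, so only finitely many indices matter. If $\min(a,b)\leq 0$, then $P$ is an arbitrary multiple of bounded degree of a monic polynomial, and contributes a smooth factor.

Suppose that $a,b\geq 1$. Since $d-|\gamma|\geq a+b$, division with remainder
\[
P=w^b(w-u)^a\,Q+R,\qquad \deg R<a+b,
\]
is an invertible linear change of coordinates over $\C[u]$. The coefficients of $Q$ are free, and (\ref{equ.divisibility}) is a condition on $R$. If $a\leq b$, it says that $R=w^bq(w-u)$ with $\deg q<a$ and
\begin{equation}\label{equ.toeplitz}
(u+\varepsilon)^b\,q(\varepsilon)=0\qquad\text{in }A[\varepsilon]/(\varepsilon^a).
\end{equation}
If $a>b$, it says that $R=(w-u)^aq(w)$ with $\deg q<b$ and $(\varepsilon-u)^aq(\varepsilon)=0$ in $A[\varepsilon]/(\varepsilon^b)$. In both cases, by the Lemma in the Appendix, a linear change of the coefficients of $q$, invertible over $\C[u]$, produces coordinates in which the ideal of these equations is generated by
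\[
u^ev_e,\qquad e=|a-b|+1,\ |a-b|+3,\ \dots,\ a+b-1.
\]
Let $c=a+b$. A given exponent $e$ can occur only when $c-e$ is positive and odd, and it then occurs for exactly $e$ pairs $(a,b)$. There are $\binom{2m-c-1}{m-1}$ multi-indices with $|\gamma|=m-c$. So $e$ occurs $N_e$ times in all. We let $v(F)$ be the value of the new coordinates at $u=0$, $F_0=F$, and (1) follows.

We have $v(F)=0$ if and only if $w^{a+b}$ divides the polynomial $P_{a,b,\gamma}$ of $F$ whenever $a,b\geq1$. For $\min(a,b)\leq0$ this divisibility already follows from the regularity of $F$. This proves (2). Finally, $G_k$ has a single nonzero polynomial, namely $P=w^k$ with $(a,b)=(1,k)$. For this index $q$ is a constant, equal to $1$ at $G_k$, and (\ref{equ.toeplitz}) reads $u^kq=0$. This proves (3).
\end{proof}

\begin{remark}\label{rem.gross}
If $F\in V_0$, the Kuranishi space of $X$ has two irreducible components, corresponding to $u=0$ and $v=0$. For $d=n+1$ this is the phenomenon discovered in \cite{gross}. Such an $X$ is not terminal: it has multiplicity $\mu\geq m$ along $\Gamma$, and blowing up $\Gamma$ produces an exceptional divisor of nonpositive discrepancy, since adjunction gives the coefficient $m-\mu$. For threefolds, where $m=2$, the only exponent is $e=1$, so a divisor which follows $Y$ to first order follows it to all orders. The exponents $e\geq2$ first appear for $n=4$.
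\end{remark}

\section{An obstructed minimal model}\label{sec.main}

We need a converse, for general divisors, to the observation on discrepancies in Remark \ref{rem.gross}.

\begin{lemma}\label{lem.terminal}
Let $V\subset H^0(Y,L)$ be a linear subspace whose general member is smooth outside $\Gamma$. Assume that $V\not\subset V_0$ and that the base ideal $\mathfrak{b}$ of $V$ contains $x^m,y_1^m,\dots,y_m^m$ locally along $\Gamma$. Then the general member $X$ of $V$ is normal and has terminal singularities.
\end{lemma}

\begin{proof}
The hypersurface $X$ is singular in dimension at most one, hence normal. We replace $Y$ by a neighbourhood of $\Gamma$ in which $V$ has no base points outside $\Gamma$. Let $\widetilde{Y}$ be the blow-up of $\Gamma$, and let $\pi\colon Y'\to\widetilde{Y}\to Y$ be a log resolution of $\mathfrak{b}$ which is an isomorphism outside $\Gamma$.

For a $\pi$-exceptional prime divisor $E$, denote by $b_E$ and $c_E$ the orders along $E$ of $\mathfrak{b}$ and of the ideal of $\Gamma$, and by $k_E$ and $\tilde k_E$ its discrepancies over $Y$ and over $\widetilde{Y}$. Since $\Gamma$ has codimension $m+1$, we have $k_E=mc_E+\tilde k_E$, while $b_E\leq mc_E$ by assumption. If $E$ is exceptional over the smooth variety $\widetilde{Y}$, then $k_E-b_E\geq\tilde k_E\geq1$. Otherwise $E$ is the strict transform of the exceptional divisor of $\widetilde{Y}$; then $k_E=m$, and $b_E\leq m-1$ because $V\not\subset V_0$. So $k_E-b_E\geq1$ for all $E$.

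By Bertini's theorem $\pi^*X=X'+\sum b_EE$, where the strict transform $X'$ is smooth. Adjunction gives
\[
K_{X'}=\pi^*K_X+\sum_E(k_E-b_E)E|_{X'}.
\]
Every exceptional divisor of the resolution $X'\to X$ lies in some $E$, and therefore has positive discrepancy.
\end{proof}

For $2\leq k\leq n-2$ let
\[
R_{n,k}=\frac{\C[[u,\ v_{e,i}\ :\ 1\leq e<k,\ 1\leq i\leq N_e]]}{(u^k,\ u^ev_{e,i})}.
\]
For $n=4$ we have $N_1=3$, and $R_{4,2}$ is the ring (\ref{equ.fourfold}). We now come to the main result.

\begin{theorem}\label{thm.main}
Let $n\geq4$, $2\leq k\leq n-2$ and $n-1\leq d\leq n+1$. Let $F$ be a general element of $G_k+V_0$, and let $X=\{F=0\}$. Then:
\begin{enumerate}
\item $X$ is a normal projective variety of dimension $n$, with $\omega_X=H^{d-n-1}|_X$ and $H^i(X,\Oh_X)=0$ for $0<i<n$;
\item the singular locus of $X$ is $\Gamma\cong\PP^1$, and $X$ has terminal, locally factorial hypersurface singularities;
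\item the hull of $\Def_X$ is $R_{n,k}$, up to smooth factors.
\end{enumerate}
In particular, taking $d=n+1$, in every dimension $n\geq4$ there is an obstructed Calabi-Yau variety with factorial terminal singularities.
\end{theorem}

\begin{proof}
For $h=0,1$ and $1\leq i\leq m$, the space $V_0$ contains the monomials
\[
s_h^{d-m}y_i^d,\qquad s_h^{2d-m}x^d,\qquad y_i^mz^{d-m},\qquad s_h^mx^mz^{d-m}.
\]
The first two kinds have no common zero outside $\Gamma$, and the last two generate $(x^m,y_1^m,\dots,y_m^m)$ near $\Gamma$. By Bertini's theorem and Lemma \ref{lem.terminal}, applied to $V=\C G_k+V_0$, the divisor $X$ is smooth outside $\Gamma$, normal and terminal. It is singular along $\Gamma$, where its multiplicity is $m-1\geq2$.

The formula for $\omega_X$ is adjunction. Moreover $H^i(Y,L^{-1})=0$ for $i\leq n$: if $d\leq n$ the sheaf $L^{-1}$ has no cohomology on the fibres of $p$, and if $d=n+1$ it is $\omega_Y$. So $H^i(X,\Oh_X)=H^i(Y,\Oh_Y)$ for $i<n$. In particular $X$ is connected, and (1) is proved.

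By Proposition \ref{prop.equation}, the point $v(F)=v(G_k)$ has a single nonzero coordinate $v_{k,i}$. In the local ring of $K$ at $(0,v(F))$ this coordinate is a unit, and the corresponding equation becomes $u^k=0$. The other equations with $e\geq k$ are then redundant, and the coordinates with $e<k$ vanish at our point. Hence $M_F$ is pro-represented by a power series ring over $R_{n,k}$. By Lemma \ref{lem.cohomology} the same ring is a power series ring over the hull of $\Def_X$. This proves (3).

It remains to prove factoriality. By Grothendieck's theorem \cite[XI, Corollaire 3.14]{SGA2}, a complete intersection local ring which is factorial in codimension at most three is factorial. For $n\geq5$ the variety $X$ is smooth in codimension three, and we are done. For $n=4$ we must show that every Weil divisor $D$ on $X$ is Cartier at the generic point of $\Gamma$.

Let $X_t$ be the fibre of $X$ over a general point $[1:t]\in\PP^1$. It is smooth outside $\Gamma$, and in the chart $z=1$ it has equation
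\[
x^2+f(y)+x\,q_t(x,y)+(\text{terms of order}\geq4)=0,
\]
where $f$ is a general cubic form in $y_1,y_2,y_3$ and $q_t$ is a quadratic form. The splitting lemma turns this into $x^2+f(y)+g(y)$ with $g$ of order at least $4$. The Jacobian ideal $J$ of $f$ satisfies $(y)^4\subset(y)^2J$, so $f$ is $3$-determined and the singularity of $X_t$ is analytically $x^2+f(y)=0$. By the Thom-Sebastiani theorem, its monodromy eigenvalues have the form $-\zeta$ with $\zeta^3=1$, and none of them is $1$. The link is therefore a simply connected rational homology $5$-sphere \cite{milnor}, and its second integral cohomology group vanishes. On a small punctured Stein neighbourhood we also have $H^1(\Oh)=0$, as the depth is three. By the exponential sequence, the singularity is factorial.

For general $t$, the restriction of $\Oh_X(D)$ to $X_t$ is reflexive of rank one, hence invertible. By Nakayama's lemma $D$ is Cartier at the point $X_t\cap\Gamma$, and so at the generic point of $\Gamma$.
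\end{proof}

\begin{remark}
For the Calabi-Yau fourfold, the relation $u^2=0$ can be read off from
\[
e^{u\xi}(s_0x^2z^3)=s_0x^2z^3+2u\,\frac{xz^4}{s_1}+u^2\,\frac{z^5}{s_0s_1^2}:
\]
the linear term is regular on $U_1$, while the quadratic term is regular on neither chart. In general, the tangent vector $\partial/\partial u$ gives a first order deformation of $X$ which extends over $\C[t]/(t^k)$ and admits no extension over $\C[t]/(t^{k+1})$. For $k\geq3$ the tangent cone of $R_{n,k}$ is not cut out by quadrics, so no formal DGLA controls the deformations of $X$.
\end{remark}

\section{Geometric applications}\label{sec.applications}

The sections $z$, $s_hy_i$ and $s_hs_lx$ of $H$ map $Y$ onto the cone over a smooth rational normal scroll. This morphism contracts $\Gamma$ to the vertex and is an isomorphism elsewhere. In particular, for $d\leq n$ the variety $X$ of Theorem \ref{thm.main} is an obstructed weak Fano variety. For any $d$, Stein factorization gives a morphism $X\to\overline{X}$ onto a normal projective variety, which contracts $\Gamma$ to a point $o$ and is an isomorphism outside $\Gamma$.

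\begin{corollary}\label{cor.isolated}
Let $n\geq4$ and $2\leq k\leq n-2$. The variety $\overline{X}$ is Calabi-Yau for $d=n+1$ and Fano for $d=n-1,n$. Its only singular point $o$ is Gorenstein and terminal, and the hull of $\Def_{\overline{X}}$ is $R_{n,k}$ up to smooth factors. Moreover, the isolated singularity $(\overline{X},o)$ is itself obstructed.
\end{corollary}

\begin{proof}
The bundle $H$ descends to an ample line bundle $\overline{H}$ on $\overline{X}$. Since the contraction is small, $\omega_{\overline{X}}=\overline{H}^{\,d-n-1}$, and $\overline{X}$ has the same exceptional divisors and discrepancies as $X$. Thus $\overline{X}$ is terminal. It follows that it has rational, hence Cohen-Macaulay, singularities, and that $H^i(\Oh_{\overline{X}})=H^i(\Oh_X)$. The point $o$ is singular, because a smooth variety admits no nontrivial small modification. As $\Gamma$ has codimension $n-1\geq3$ in $X$, Proposition \ref{prop.depth} gives
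\[
\Def_{\overline{X}}\cong\Def_{X\setminus\Gamma}\cong\Def_X.
\]

For the last assertion, denote by a superscript $\circ$ the locus $z\neq0$. Then $\overline{X}^\circ$ is affine with only one singular point, so its deformation functor has the same hull as that of the germ $(\overline{X},o)$. As before, $\Def_{\overline{X}^\circ}\cong\Def_{X^\circ}$. We show that this functor is not smooth.

The variety $Y^\circ$ is the total space of $\mathcal{N}=\Oh(-1)^m\oplus\Oh(-2)$ over $\PP^1$. It is covered by the two affine sets $U_i^\circ$, so the second cohomology of every coherent sheaf on it vanishes. The sheaf $p_*\Oh_{Y^\circ}$ is the sum of $\Oh$ and of line bundles of positive degree. Therefore $H^1(\Oh_{Y^\circ})=H^1(p^*\T_{\PP^1})=0$, and $H^1(p^*\mathcal{N})$ is spanned by $\xi$. Thus Proposition \ref{prop.smooth} applies to $Y^\circ$, and the corresponding functor $M_F^\circ$ is smooth over $\Def_{X^\circ}$.

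Restriction from $Y$ to $Y^\circ$ is an isomorphism on the obstruction spaces (\ref{equ.H2}). Indeed, in both cases the quotient of $L(U_{01})$ by $L(U_0)+L(U_1)$ has as a basis the monomials in which both $s_0$ and $s_1$ have negative exponent. If such a monomial contains $x^jy^\gamma$, then $2j+|\gamma|\leq m-2$, so that the exponent of $z$ is automatically positive. Now $M_F$ is not smooth, so some element of it has a nonzero obstruction along some small extension. The restriction of this element to $M_F^\circ$ does not lift either. Since $M^\circ_F\to\Def_{X^\circ}$ is smooth, neither does its image in $\Def_{X^\circ}$.
\end{proof}

The contraction of $\Gamma$ is one side of a flop, and the other side behaves differently.

\begin{corollary}\label{cor.flop}
There are two projective Calabi-Yau fourfolds with $\mathbb{Q}$-factorial terminal singularities, isomorphic in codimension one, of which one is obstructed and the other is not.
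\end{corollary}

\begin{proof}
Let $X=\{F=0\}$ be as in Theorem \ref{thm.main}, with $n=4$ and $d=5$. Let $W\subset\A^7$ be the complement of $\{s_0=s_1=z=0\}\cup\{x=y=0\}$ in the hypersurface $F=0$. Then $X^+=W/(\C^*)^2$ is the projective GIT quotient for the character $(2,-1)$. The locus $(s_0,s_1)\neq0$ in $X^+$ is $X\setminus\Gamma$, and its complement is a surface.

Along this surface we may set $z=1$. On $s_0=s_1=0$ the polynomial $F$ restricts to the smooth cubic $f(y)$, and on $s_0=s_1=y=0$ we have $\partial F/\partial s_0=x^2\neq0$. So $W$ is smooth. The torus acts freely except on the orbit $s_0=s_1=y=0$, whose stabilizer has order two and changes the sign of the transverse coordinates $s_1,y_1,y_2,y_3$. Hence $X^+$ has a single singular point, of type $\C^4/\pm1$, which is Gorenstein, terminal and $\mathbb{Q}$-factorial. Its canonical class is trivial, since this is so in codimension one. Finally, projective Calabi-Yau orbifolds which are smooth in codimension two are unobstructed \cite{ran}.
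\end{proof}

In the examples above, the nilpotents are supported on the proper closed subset of the Kuranishi space where the coordinates $v_{1,i}$ vanish. These coordinates can be removed by a symmetry, using the standard device of a free quotient of a product.

\begin{corollary}\label{cor.nonreduced}
There is a projective sevenfold with terminal hypersurface singularities, trivial dualizing sheaf and $H^1(\Oh)=H^2(\Oh)=0$, whose deformation functor has hull $\C[u]/(u^2)$ up to smooth factors. Its Kuranishi space is thus generically nonreduced.
\end{corollary}

\begin{proof}
Take $n=4$, $d=5$, and let $\iota$ be the involution changing the signs of $s_1$ and $x$. The space $V$ of invariant sections of $L$ contains
\[
s_0^2y_i^5,\quad s_1^2y_i^5,\quad s_1^7x^5,\quad s_0^5x^4z,\quad y_i^3z^2,\quad s_1^3x^3z^2,\quad G_2=s_0x^2z^3.
\]
Outside $\Gamma$ the only possible base point is $s_1=y=z=0$, where $s_0^5x^4z$ vanishes to order one. So the general member $X=\{F=0\}$ of $V$ is smooth outside $\Gamma$. The last three kinds of monomials show that the base ideal contains $x^3$ and the $y_i^3$ near $\Gamma$. By Lemma \ref{lem.terminal}, $X$ is a terminal Calabi-Yau fourfold. Since $\iota$ fixes $F$ and has determinant one on the variables, it preserves the residue $4$-form of $X$.

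The involution preserves $U_0$, $U_1$, $\xi$ and $w$, and multiplies the summand of index $(a,b,\gamma)$ in (\ref{equ.expansion}) by $(-1)^b$. Taking invariants is exact, so the proof of Proposition \ref{prop.smooth} shows that the functor $M_F^\iota$ of invariant solutions is smooth over the functor $\Def^\iota_X$ of equivariant deformations. The only invariant index with $a,b\geq1$ is $(1,2,0)$, and the coefficient of $G_2$ in $F$ is nonzero. By the proof of Proposition \ref{prop.equation}, $M_F^\iota$ is pro-represented by a power series ring over $\C[u]/(u^2)$.

Let $Z\subset\PP^7$ be the intersection of four general diagonal quadrics, and let $\iota$ act on it by changing the signs of four coordinates. This action on the Calabi-Yau threefold $Z$ is free, and so preserves the $3$-form, by the holomorphic Lefschetz formula. The \'etale quotient $X'=(X\times Z)/\iota$ then has the required singularities, dualizing sheaf and cohomology. Its deformations are the equivariant deformations of $X\times Z$.

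Since $H^1(\Oh_X)=H^1(\Oh_Z)=0$, the K\"unneth formula for the cotangent complex shows that $\Def^\iota_X\times\Def^\iota_Z\to\Def_{X'}$ is bijective on tangent spaces and injective on obstruction spaces. It is therefore smooth. To conclude, $\Def^\iota_Z=\Def_{Z/\iota}$ is smooth by the Bogomolov-Tian-Todorov theorem.
\end{proof}

\begin{remark}
By Proposition \ref{prop.equation} and Remark \ref{rem.gross}, every terminal member of $|L|$ has smooth \emph{reduced} Kuranishi space. We do not know whether this holds for all terminal Calabi-Yau varieties. Nor do we know whether an obstructed terminal Calabi-Yau variety can be $\mathbb{Q}$-factorial and have isolated singularities at the same time.
\end{remark}

\section{Appendix: the elementary divisors of $(u+\varepsilon)^b$}

We prove here the elementary fact used to diagonalize equation (\ref{equ.toeplitz}). It is a form of the classical Clebsch-Gordan rule for Jordan blocks.

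\begin{lemma*}
Let $1\leq a\leq b$. Multiplication by $(u+\varepsilon)^b$ on the free $\C[u]$-module $\C[u,\varepsilon]/(\varepsilon^a)$ has Smith normal form
\[
\operatorname{diag}(u^{b-a+1},u^{b-a+3},\dots,u^{b+a-1}).
\]
\end{lemma*}

\begin{proof}
In the basis $1,\varepsilon,\dots,\varepsilon^{a-1}$, the entry in row $i$ and column $j$ is $\binom{b}{i-j}u^{b-i+j}$. The $r\times r$ minor with rows $I$ and columns $J$ is therefore a constant multiple of the power of $u$ with exponent
\[
rb-\sum_{i\in I}i+\sum_{j\in J}j\ \geq\ r(b-a+r).
\]
Equality holds for the last $r$ rows and the first $r$ columns. For this minor the constant is
\[
\det\left(\binom{b}{a-r+i-j}\right)_{0\leq i,j<r}.
\]
By the dual Jacobi-Trudi identity \cite[I, (3.5)]{macdonald}, it is the value at $(1,\dots,1)\in\C^b$ of the Schur polynomial of the partition with $a-r$ parts equal to $r$. This value is positive, because $a-r\leq b$. Hence the greatest common divisor of the $r\times r$ minors is $u^{r(b-a+r)}$. The quotient of two consecutive ones is $u^{b-a+2r-1}$, as claimed.
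\end{proof}

\end{document}
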